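# How many exponentials does a product formula need?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the order conditions for a splitting method of order $p$ can be solved exactly with polynomially many exponentials. An explicit formula with real coefficients uses $O(p^6)$, and every formula needs at least $p^2/8$. We also determine the optimal power of the logarithm in Hamiltonian simulation by product formulas. For time $T$ and error $\varepsilon$ with $e^{-T}\le\varepsilon\le T^{-\gamma}$, the least number of exponentials is $T\log^{1+o(1)}(1/\varepsilon)$. The best previous upper bound had exponent $4/3$.

## 1. Introduction

Let $m\ge2$ and $X=X_1+\dots+X_m$. A *product formula of length $n$* is an expression
$$w=e^{t_1X_{a_1}}\cdots e^{t_nX_{a_n}},\qquad t_j\in\mathbb R,$$
whose indices and coefficients do not depend on the operators $X_a$. There are two standard measures of its cost.

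* $\mathrm{Ord}_m(p)$ is the least length of a formula of *order $p$*. This means that $w=e^X$ modulo terms of degree greater than $p$ in the free algebra.
* $\mathrm{Sim}_m(T,\varepsilon)$ is the least length of a formula with $\|w-e^{TX}\|\le\varepsilon$ for all skew-Hermitian matrices $X_a$, of any size, with $\sum_a\|X_a\|\le1$. The coefficients may depend arbitrarily on $T$ and $\varepsilon$.

### Previous results

The recursions of Yoshida [15] and Suzuki [11] reach even order $p$ with $O(m3^{p/2})$ or $O(m5^{p/2})$ exponentials. Shorter formulas are known for particular orders [4]. However, the known general solutions of the order conditions have exponential length, and the number of these conditions is itself exponential in $p$.

Optimizing Suzuki's order gives $\mathrm{Sim}_m\le mTe^{O(\sqrt L)}$, where $L=\log(T/\varepsilon)$ [2]. Murota, Dai and Koczor [9] recently proved, for fixed $m$,
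$$\mathrm{Sim}_m(T,\varepsilon)=O\big((TL^{4/3}+L^2)\log^2L\big).\tag{1}$$
Their cancellation order refers to an auxiliary step, on which the coefficients and the length of the circuit depend. Thus (1) does not bound $\mathrm{Ord}_m(p)$.

In oracle models, simulation needs $\Omega(T)$ queries [2] and $\Omega(\log(1/\varepsilon)/\log\log(1/\varepsilon))$ queries [3]. These costs do not multiply: quantum signal processing, which uses ancillas, needs only $O(T+\log(1/\varepsilon))$ queries [8]. I know of no earlier bound excluding such additive scaling for product formulas, and of no earlier superlinear lower bound for $\mathrm{Ord}_2(p)$.

### New results

Throughout, $c,C,\varepsilon_0$ denote positive absolute constants.

**Theorem 1.** For all $m\ge2$ and $p\ge1$,
$$\lfloor m/2\rfloor\,p^2/8\le \mathrm{Ord}_m(p)\le Cmp^6 .$$

**Theorem 2.** For all $m\ge2$, $T\ge1$ and $0<\varepsilon\le\varepsilon_0$, with $L=\log(T/\varepsilon)$,
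$$c\,mT\,\frac{\log(1/\varepsilon)}{\log\log(1/\varepsilon)}\le\mathrm{Sim}_m(T,\varepsilon)\le C\,m\,(T+L)\,L\log^5L .$$
In particular, for fixed $\gamma>0$ and $e^{-T}\le\varepsilon\le T^{-\gamma}$, we have $\mathrm{Sim}_m(T,\varepsilon)=mT\log^{1+o(1)}(1/\varepsilon)$ as $\varepsilon\to0$.

Theorem 1 shows that exact high order is not exponentially expensive. Theorem 2 lowers the exponent $4/3$ in (1) to $1$ and shows that $1$ is optimal. It also excludes every bound of the form $CT+f(\varepsilon)$.

Three gaps remain: the exponent in Theorem 1, the short-time regime $T\ll L$, and a factor $\log^{1+o(1)}T$ when $\varepsilon$ is constant. The constructions are asymptotic and are not competitive at small orders.

### Method

The starting point is the device behind the complex random walks of Bonaccorsi and Mazzucchi [5, Lemma 1]: one average over the $N$th roots of unity kills all moments of orders $1,\dots,N-1$. Its noncommutative form is the polygon cancellation of [9], which has precursors in Uhrig's dynamical decoupling [13, 14].

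For Theorem 1 we use roots of unity a second time. We sample time along a rotation of the circle, so that the sampling orbit closes exactly at every nontrivial vertex of the polygon.

The upper bound in Theorem 2 applies a version of the construction of [9] to its own output. Both lower bounds adapt the classical argument that tests a cubature rule on a square [10].

We use the Strang stage
$$S_2(z)=P(-z)^{-1}P(z),\qquad P(z)=e^{zX_m/2}\cdots e^{zX_1/2}.$$
It has $2m-1$ exponentials and satisfies $S_2(-z)=S_2(z)^{-1}$ and $S_2'(0)=X$.

## 2. Polygon cancellation

Fix $N\ge1$ and put $\theta_j=\pi j/N$. Let $g$ be an even, $2\pi$-periodic function with values in a group. Define, with factors ordered from left to right,
$$W(\theta)=\prod_{j=0}^{2N-1}g(\theta+\theta_j)^{(-1)^{j+1}} .$$
Then
$$g(0)\,W(0)=g(\theta_1)\,g(\theta_2)^{-1}g(\theta_3)\cdots g(\theta_{2N-1}).\tag{2}$$
In the commutative case, $\log W$ is the difference of two sums over rotated copies of the $N$th roots of unity.

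**Lemma 3** ([9]). $W(\theta)=1$ whenever $\cos N\theta=0$.

*Proof.* Write $\theta=(2l+1)\pi/(2N)$ and $\gamma_r=g((2r+1)\pi/(2N))$. Then $W(\theta)$ is a cyclic rotation, hence a conjugate, of $\prod_{r=0}^{2N-1}\gamma_r^{(-1)^{r-l+1}}$. The factors $\gamma_r$ and $\gamma_{2N-1-r}$ are equal and have opposite exponents. So this product cancels from the middle outwards. ∎

## 3. Exact order with polynomial length

It suffices to treat $p$ divisible by $4$. Put
$$D(\alpha)=\prod_{r=2}^p\frac{\sin r\alpha}{r\sin\alpha}.$$
This is a real, even trigonometric polynomial of degree $\Delta=p(p-1)/2$, with $D(0)=1$. It is $\pi$-periodic because $\Delta$ is even.

Let $N$ be the power of two with $p^2(p+1)/4<N\le p^2(p+1)/2$. For $1\le j<2N$ set
$$n_j=\frac N{\gcd(j,N)},\qquad z_{j,k}=\tfrac12D(\theta_j/2)\big(\cos k\theta_j-\cos(k+1)\theta_j\big),$$
$$G_j=S_2(z_{j,n_j-1})\cdots S_2(z_{j,1})S_2(z_{j,0}).$$

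**Proposition 4.** The formula $G_1G_2^{-1}G_3\cdots G_{2N-1}$ has order $p$. It has at most $p^4(p+1)^2/3$ Strang stages.

We work in the free algebra modulo terms of degree greater than $p$. Subscripts on $Y$, $P$ and $W$ denote homogeneous components, with $P(z)=\sum_lz^lP_l$.

**Lemma 5.** There is a function $Y(\varphi,\alpha)=1+\sum_{k=1}^pY_k(\varphi,\alpha)$ with $Y(0,\alpha)=1$ and the following properties.

(a) $Y_k$ is a trigonometric polynomial in $(\varphi,\alpha)$ that is even in $\varphi$. Its degree is at most $k$ in $\varphi$ and at most $k(\Delta+p)$ in $\alpha$.

(b) $Y(\varphi+\alpha,\alpha)=S_2(z)\,Y(\varphi-\alpha,\alpha)$, where $z=D(\alpha)\sin\alpha\sin\varphi$.

(c) $Y$ is even and $\pi$-periodic in $\alpha$.

(d) $Y(\pi,0)=e^X$.

*Proof.* Suppress the second argument. Equation (b) reads $P(-z)Y(\varphi+\alpha)=P(z)Y(\varphi-\alpha)$. Its component of degree $k$ is
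$$Y_k(\varphi+\alpha)-Y_k(\varphi-\alpha)=\sum_{l=1}^kz^lP_l\big[Y_{k-l}(\varphi-\alpha)-(-1)^lY_{k-l}(\varphi+\alpha)\big].\tag{3}$$
Suppose that $Y_0=1,\dots,Y_{k-1}$ satisfy (a). The right side of (3) is then odd in $\varphi$ and has degree at most $k$ in $\varphi$. Its degree in $\alpha$ is at most
$$\max_{1\le l\le k}\big[l(\Delta+1)+(k-l)(\Delta+p)+(k-l)\big]\le k(\Delta+p).$$
Every term contains a factor $z$. Hence the right side equals
$$D(\alpha)\sin\alpha\sum_{r=1}^kb_r(\alpha)\sin r\varphi$$
for some trigonometric polynomials $b_r$. Define
$$Y_k(\varphi,\alpha)=\sum_{r=1}^k\frac{D(\alpha)\sin\alpha}{2\sin r\alpha}\,b_r(\alpha)\,(1-\cos r\varphi).$$
Each fraction is a trigonometric polynomial, by the choice of $D$ and because $r\le p$. Division by $\sin r\alpha$ does not raise the degree. So $Y_k$ satisfies (a) and vanishes at $\varphi=0$. It solves (3) because
$$\cos r(\varphi-\alpha)-\cos r(\varphi+\alpha)=2\sin r\alpha\sin r\varphi .$$
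This proves (a) and (b) for every $\alpha$.

If $\alpha/\pi$ is irrational, then (b) has only one continuous $2\pi$-periodic solution with $Y(0)=1$, since it determines $Y$ on a dense set. The equation is unchanged by $\alpha\mapsto-\alpha$. It is also unchanged by $\alpha\mapsto\alpha+\pi$, after renaming $\varphi+\pi$ as $\varphi$. This gives (c) for irrational $\alpha/\pi$, and continuity gives it for all $\alpha$.

Finally, differentiate (b) in $\alpha$ at $\alpha=0$. This gives $2\partial_\varphi Y(\varphi,0)=\sin\varphi\,XY(\varphi,0)$. Hence $Y(\varphi,0)=e^{(1-\cos\varphi)X/2}$, which proves (d). ∎

*Proof of Proposition 4.* Put $g(\theta)=Y(\pi,\theta/2)$. By Lemma 5, $g$ is even and $2\pi$-periodic, and $g(0)=e^X$. Its component of degree $k$ is a trigonometric polynomial in $\theta$ of degree at most $kp(p+1)/4$.

This last property is preserved by translations, products and inverses. So for $1\le k\le p$ the component $W_k$ has degree less than $N$. By Lemma 3 it has $2N$ zeros in a period, and therefore vanishes identically. Thus $W=1$, and (2) gives
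$$e^X=g(\theta_1)g(\theta_2)^{-1}\cdots g(\theta_{2N-1}).$$

It remains to identify the factors. With $\alpha=\theta_j/2$, equation (b) gives
$$Y((k+1)\theta_j,\alpha)=S_2(z_{j,k})\,Y(k\theta_j,\alpha).$$
Since $N$ is a power of two and $0<j<2N$, the angle $n_j\theta_j$ is an odd multiple of $\pi$. Therefore $g(\theta_j)=Y(n_j\theta_j,\alpha)=G_j$.

Exactly $N/2^v$ indices $j$ have $\gcd(j,N)=2^v$. Hence $\sum_jn_j\le\frac43N^2\le p^4(p+1)^2/3$. ∎

## 4. The quadratic lower bound

Setting all but two of the $X_a$ equal to zero turns a formula for $m$ terms into one for two terms. Doing this for $\lfloor m/2\rfloor$ disjoint pairs gives
$$\mathrm{Ord}_m\ge\lfloor m/2\rfloor\,\mathrm{Ord}_2,\qquad \mathrm{Sim}_m\ge\lfloor m/2\rfloor\,\mathrm{Sim}_2.\tag{4}$$

Let $m=2$, and let $w$ have order $p$ and length $n$. Let $\Gamma$ be the planar path from the origin whose $j$th edge has displacement $t_j$ along axis $a_j$. It ends at $(1,1)$. If $Z$ is the partial product along $\Gamma$, then
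$$w=1+\int_\Gamma Z\,(X_1\,dx+X_2\,dy).$$
Keep the monomials that end in $X_1$, delete that last letter, and let the letters commute. The result is $\int_\Gamma e^{xX_1+yX_2}dx$. Applied to $e^X$, the same operation gives the same integral over the diagonal segment from $(0,0)$ to $(1,1)$. The letter $X_2$ is treated likewise. So every one-form with polynomial coefficients of degree less than $p$ has the same integral over $\Gamma$ and over the diagonal segment.

Let $d=\lceil p/2\rceil-1$, and suppose that $n<\binom{d+2}2$. Then some nonzero real polynomial $q(x,y)$ of degree at most $d$ vanishes at every vertex of $\Gamma$ with $x\ne y$. Take $q$ of least degree, so that $x-y$ does not divide it. Put
$$f=(x-y)q^2,\qquad \omega=f_x\,dx-f_y\,dy.$$
The coefficients of $\omega$ have degree at most $2d<p$.

On each edge of $\Gamma$ we have $\omega=\pm df$, and $f$ vanishes at every vertex. Thus $\int_\Gamma\omega=0$. But the integral over the diagonal is $2\int_0^1q(s,s)^2ds>0$, a contradiction.

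Hence $n\ge\binom{d+2}2\ge p^2/8$. With (4) and Proposition 4, this proves Theorem 1. ∎

## 5. The lower bound for simulation

**Proposition 6.** There is an absolute constant $T_0$ with the following property. Let $T\ge T_0$ and $0<\varepsilon\le1$. Suppose that a formula of length $n$ satisfies
$$\|w(iA,iB)-e^{iT(A+B)}\|\le\varepsilon\tag{5}$$
for all Hermitian matrices $A,B$ of norm at most $7$. Then $\log(1/\varepsilon)\le CM\log M$, where $M=2+n/T$.

This implies the lower bound in Theorem 2. Reduce to $m=2$ by (4), rescale time by $14$, and repeat the formula $\lceil14T_0\rceil$ times. These steps change $n/T$ and $\varepsilon$ by constant factors. For small $\varepsilon$, the conclusion forces $n/T\ge c\log(1/\varepsilon)/\log\log(1/\varepsilon)$.

To prove the proposition, we test the formula on a particle moving past a weak scatterer. This gives an approximate, local version of the identity in Section 4. We then count dimensions of band-limited functions, in the spirit of Landau [7].

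Inequality (5) extends to self-adjoint operators of norm at most $7$ on a separable Hilbert space. Indeed, their finite-rank compressions, and the exponentials of those compressions, converge strongly.

### Step 1. The test operators

Let $\mathcal K\subset L^2(\mathbb R)$ consist of the functions with Fourier support in $[-6,6]$. On $\mathcal K$ let $\Omega=i\,d/dx$. Then $\|\Omega\|=6$, and $e^{is\Omega}$ is translation by $s$. Fix two real Schwartz functions in $\mathcal K$:

* $\phi$, with Fourier support in $[-5,5]$, whose integer translates $\phi_k$ are orthonormal. A smooth Meyer scaling function has these properties [6].
* $\psi$, even, with $\psi*f=f$ whenever $f$ has Fourier support in $[-5,5]$.

Put $\psi_s=\psi(\cdot-s)$ and $\Pi_s=|\psi_s\rangle\langle\psi_s|$. For $f,\tilde f$ in the span of the $\phi_k$,
$$\langle\tilde f,\Pi_sf\rangle=\overline{\tilde f(s)}\,f(s).\tag{6}$$

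We work on $\mathcal K\otimes\mathbb C^2$. Let $Z=|0\rangle\langle0|-|1\rangle\langle1|$. For $|\xi|\le1$ and $0\le\delta\le1$ define
$$A=\Omega+\tfrac\xi2Z,\qquad B=\Omega-\tfrac\xi2Z,\qquad V=\Pi_0\otimes\big(|0\rangle\langle1|+|1\rangle\langle0|\big),$$
$$A_\delta=e^{i\delta V}Ae^{-i\delta V},\qquad B_\delta=e^{-i\delta V}Be^{i\delta V}.$$
The operators $A$ and $B$ commute. With $s=x+y$ and $u=x-y$,
$$V(s,u):=e^{i(xA+yB)}Ve^{-i(xA+yB)}=\Pi_s\otimes\big(e^{i\xi u}|0\rangle\langle1|+e^{-i\xi u}|1\rangle\langle0|\big).$$

Let $w_\delta=w(iA_\delta,iB_\delta)$. Moving all the unperturbed exponentials to the right gives
$$w_\delta w_0^{-1}=U_1\cdots U_{2n},\qquad U_j=e^{i\delta\sigma_jV(s_j,u_j)}.$$
The signs $\sigma_j=\pm1$ and the points $(s_j,u_j)$ depend only on the formula. Write $\langle s\rangle=1+|s|$, and define
$$E_\xi=\sum_j\sigma_je^{i\xi u_j}\Pi_{s_j}+i\xi\int_0^{2T}\Pi_s\,ds,\qquad \mu_k=\sum_j\langle s_j-k\rangle^{-2}.$$

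### Step 2. Linearization

We claim that, for all $k\in\mathbb Z$ and $|\xi|\le1$,
$$\|E_\xi\phi_k\|\le C\sqrt\varepsilon\,(1+\mu_k)^2.\tag{7}$$

Say that an operator is *located at $s$ with size $\lambda$* if it has the form
$$\sum_{a,b\in\{0,1\}}|\psi_s^{(a)}\rangle\langle\psi_s^{(b)}|\otimes M_{ab},\qquad\|M_{ab}\|\le\lambda,$$
where superscripts denote derivatives. Put $\chi=\phi_k\otimes|1\rangle$. If $K,\tilde K$ are located at $s,\tilde s$ with sizes $\lambda,\tilde\lambda$, then
$$\|K\chi\|\le C\lambda\langle s-k\rangle^{-2},\qquad\|\tilde KK\chi\|\le C\lambda\tilde\lambda\,\langle\tilde s-k\rangle^{-2}\langle s-k\rangle^{-2}.\tag{8}$$
The first bound is Schwartz decay. For the second, Schwartz decay gives the factor $\langle\tilde s-s\rangle^{-2}\langle s-k\rangle^{-4}$, and $\langle\tilde s-k\rangle\le\langle\tilde s-s\rangle\langle s-k\rangle$.

*The formula.* The operators $U_j-1$ and $U_j-1-i\delta\sigma_jV(s_j,u_j)$ are located at $s_j$, with sizes $C\delta$ and $C\delta^2$. We have the identity
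$$U_1\cdots U_{2n}=1+\sum_j(U_j-1)+\sum_{l<j}U_1\cdots U_{l-1}(U_l-1)(U_j-1).$$
Unitarity and (8) therefore give
$$w_\delta w_0^{-1}\chi=\chi+i\delta\sum_j\sigma_je^{i\xi u_j}\Pi_{s_j}\phi_k\otimes|0\rangle+O\big(\delta^2(1+\mu_k)^2\big).\tag{9}$$

*The exact evolution.* Put $K=A_\delta+B_\delta-2\Omega$. The operator $e^{\pm i\delta V}-1$ is $\Pi_0$ tensored with a matrix that is smooth in $\delta$ and zero at $\delta=0$. Hence $K$ and $K-i\delta\xi[V,Z]$ are located at $0$, with sizes $C\delta$ and $C\delta^2$.

Let $K(t)=e^{2it\Omega}Ke^{-2it\Omega}$, which is located at $2t$, and let $R(t)=e^{it(A_\delta+B_\delta)}e^{-2it\Omega}$. Then $R'(t)=iR(t)K(t)$, so
$$R(T)=1+i\int_0^TK(t)\,dt-\int_0^T\!\!\int_0^tR(t')K(t')K(t)\,dt'\,dt .$$
Use (8), unitarity, and $[V,Z](f\otimes|1\rangle)=-2\Pi_0f\otimes|0\rangle$. They give
$$R(T)\chi=\chi+i\delta(-i\xi)\int_0^{2T}\Pi_s\phi_k\,ds\otimes|0\rangle+O(\delta^2),\tag{10}$$
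uniformly in $T$.

By (5), $\|w_\delta w_0^{-1}-R(T)\|\le2\varepsilon$. Subtract (10) from (9) and take $\delta=\sqrt\varepsilon$. This proves (7).

### Step 3. A large space of test functions

Put $d=\lceil16M\rceil$. We have $\sum_k\mu_k\le Cn$. So, for $T_0$ large, at least $T/2$ integers $k\in[T/2,3T/2]$ satisfy $\mu_k\le Cd$. Let $\mathcal G$ be the span of the corresponding $\phi_k$.

Consider three nonnegative quadratic forms on $\mathcal G$:
$$Q_1(f)=\int_{\mathbb R\setminus[0,2T]}|f|^2,\qquad Q_2(f)=\sum_j|f(s_j)|^2,\qquad Q_3(f)=\sum_{|q|\le2d+1}\|E_{q/(2d+1)}f\|^2 ,$$
where $q$ runs over integers. On each basis vector $\phi_k$ they are at most $1/8$, $Cd$ and $C\varepsilon d^5$ respectively. The first bound holds for $T_0$ large, and the third follows from (7).

If a nonnegative form has trace at most $b\dim\mathcal G$, then at most a quarter of its eigenvalues exceed $4b$. Intersecting three spectral subspaces, we get a space $\mathcal F\subset\mathcal G$ with $\dim\mathcal F\ge T/8$ on which
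$$Q_1(f)\le\tfrac12\|f\|^2,\qquad Q_2(f)\le Cd\|f\|^2,\qquad Q_3(f)\le C\varepsilon d^5\|f\|^2.\tag{11}$$

Define
$$\Lambda(F)=\sum_j\sigma_jF(s_j,u_j)+\int_0^{2T}\partial_uF(s,0)\,ds,\qquad v(u)=\sin\frac u{2d+1}.$$
By (6), $\Lambda\big(e^{i\xi u}\,\overline{\tilde f}f\big)=\langle\tilde f,E_\xi f\rangle$. For $0\le a\le2d+1$, the power $v^a$ is a combination of the functions $e^{iqu/(2d+1)}$ with $|q|\le 2d+1$, and the absolute values of its coefficients sum to $1$. Hence
$$\big|\Lambda\big(v^a\,\overline{\tilde f}f\big)\big|\le C\sqrt\varepsilon\,d^{5/2}\|\tilde f\|\,\|f\|\qquad(f,\tilde f\in\mathcal F).\tag{12}$$

### Step 4. Testing on a square

We have $(d+1)\dim\mathcal F>2n$. So there are $f_0,\dots,f_d\in\mathcal F$, not all zero, with
$$\sum_{l=0}^df_l(s_j)\,v_j^{\,l}=0\quad\text{for all }j,\qquad v_j=v(u_j).\tag{13}$$
The following is a quantitative substitute for dividing out $x-y$ in Section 4.

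Let $0<\rho<1$. Choose $r$ maximizing $\rho^r\|f_r\|$, and normalize so that $\|f_r\|=1$. Then $\|f_l\|\le\rho^{r-l}$ for all $l$. Put
$$G(s,u)=\sum_{l\ge r}f_l(s)\,v(u)^{l-r},\qquad b(s)=\sum_{l=0}^d\rho^{l-r}|f_l(s)| .$$
If $|v_j|\le\rho$, then $|G(s_j,u_j)|\le b(s_j)$. If $|v_j|>\rho$, then (13) gives
$$|G(s_j,u_j)|=\Big|\sum_{l<r}f_l(s_j)v_j^{\,l-r}\Big|\le\frac\rho{|v_j|}\,b(s_j).$$
In both cases $F=v|G|^2$ satisfies $|F(s_j,u_j)|\le\rho\,b(s_j)^2$. By Cauchy–Schwarz and (11),
$$\sum_j|F(s_j,u_j)|\le\rho(d+1)\sum_l\rho^{2(l-r)}Q_2(f_l)\le C\rho d^3 .$$
On the other hand, (11) gives
$$\int_0^{2T}\partial_uF(s,0)\,ds=\frac1{2d+1}\int_0^{2T}|f_r|^2\ge\frac1{2(2d+1)} .$$

Take $\rho=cd^{-4}$ with $c$ small. The last two estimates and (12) yield
$$\frac1{4(2d+1)}\le|\Lambda(F)|\le C\sqrt\varepsilon\,d^{5/2}\Big(\sum_{l\ge r}\|f_l\|\Big)^2\le C\sqrt\varepsilon\,d^{9/2}\rho^{-2d}.$$
Thus $\log(1/\varepsilon)\le Cd\log d$, which proves Proposition 6. ∎

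## 6. The upper bound for simulation

We first prove a version of the construction of [9] that accepts a general symmetric base step and complex arguments. The use of an auxiliary time comes from [9]. We combine it with a double-exponential change of time [12] and an interpolating flow, as in backward error analysis [1].

Put $\kappa=\int_1^\infty e^{-x}x^{-1}dx=0.219\ldots$, and let $R$ be a positive integer. Call a matrix function $S$ *$R$-admissible with generator $X$* if
$$S(z)=\exp\big(zX+zE(z)\big)\qquad(|z|\le1),$$
where

* $\|X\|\le1$, and $\|e^{tX}\|\le e^{|t|/R}$ for real $t$;
* $E$ is holomorphic and even, $E(0)=0$, and $\|E(z)\|\le R^{-2}$.

**Proposition 7.** For every sufficiently large $R$ there are $z_1,\dots,z_J\in[-1,1]$, with $J\le CR^2\log^2R$ and $\sum_iz_i=\kappa R$, such that every $R$-admissible $S$ satisfies
$$\|S(z_1)\cdots S(z_J)-e^{\kappa RX}\|\le e^{-R/2}.$$

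*Proof.* **The steps.** Put
$$v(y)=\exp(-e^{y/R}),\qquad y_*=R(1+\log4R).$$
Then $\int_0^\infty v=\kappa R$ and $\int_{y_*}^\infty v\le e^{-2R}$.

For real $y_0$, let $\beta(y_0)$ be the maximum of $|v|$ on the complex disc $|y-y_0|\le R$. Since $\cos1>1/2$, we have $\beta\le1$ everywhere, and $\beta(y_0)\le e^{-2R}$ for $y_0\ge y_*$.

For $0<h\le1$ put $K=\lceil y_*/h\rceil$ and
$$Q(h)=S(\zeta_K)\cdots S(\zeta_0),\qquad\zeta_k=\int_{kh}^{(k+1)h}v\quad(k<K),\qquad\zeta_K=\int_{Kh}^\infty v .$$

**A contraction estimate.** Let $F(y,h)$ be a holomorphic matrix function. Define $\mathcal T[F](y,h)=Z(1/2)$, where
$$Z'(t)=hF(y+th,h)Z(t),\qquad Z(-1/2)=1.$$
Put $\mathcal L[F]=h^{-1}\log\mathcal T[F]$, which is holomorphic also at $h=0$. If $F$ is even in $h$, then $\mathcal T[F](y,-h)=\mathcal T[F](y,h)^{-1}$, so $\mathcal L[F]$ is even too.

Suppose $\|F(\cdot,h)\|\le4$ on the unit disc about $y$. The Dyson series and Cauchy's estimate give $\mathcal T[F]=1+hF(y,h)+O(|h|^2)$ for small $h$. So $\mathcal N[F]:=\mathcal L[F]-F$ has norm at most $C|h|$ at $y$.

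Now let $F$ and $\tilde F$ both be bounded by $3$ on that disc. Apply Cauchy's estimate to $\lambda\mapsto\mathcal N[F+\lambda(\tilde F-F)]$, on discs of radius $1/\sup\|\tilde F-F\|$ centred in $[0,1]$. For a small absolute constant $h_0$ and all $|h|\le h_0$, this gives
$$\|\mathcal N[F](y,h)-\mathcal N[\tilde F](y,h)\|\le e^{-2}\sup_{|y'-y|\le1}\|F(y',h)-\tilde F(y',h)\|.\tag{14}$$

**An interpolating flow.** Put
$$z(y,h)=h\int_{-1/2}^{1/2}v(y+th)\,dt,\qquad \mathcal M=\frac zh\big(X+E(z)\big),$$
and iterate
$$F_0=vX,\qquad F_{k+1}=\mathcal M-\mathcal N[F_k].$$
Since $\mathcal L[F_0]=(z/h)X$, we have $F_1-F_0=(z/h)E(z)$. Induction with (14) shows that, for real $y_0$ and $0\le k<R$,
$$\|F_{k+1}-F_k\|\le R^{-2}\beta(y_0)e^{-2k}\qquad(|y-y_0|\le R-k-1,\ |h|\le h_0).$$
These bounds also keep the iterates below $3$ in norm, as (14) requires.

Each $F_k$ is even in $h$ and equals $vX$ at $h=0$. Let $F=F_{R-1}$. Since $\mathcal M-\mathcal L[F]=F_R-F_{R-1}$, for real $y$ we obtain
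$$\|F-vX\|\le2R^{-2}\beta(y),\qquad\|\mathcal T[F](y,h)-S(z(y,h))\|\le C|h|e^{-2R}.\tag{15}$$

Let $G(h)$ be the propagator of $Z'(y)=F(y,h)Z(y)$ over $[0,y_*]$. It is even and holomorphic for $|h|\le h_0$, and
$$G(0)=e^{\kappa RX}+O(e^{-2R}).$$
By (15) and Gronwall's inequality, the propagator over any subinterval of $[0,y_*+1]$, and its inverse, have norm at most
$$\exp\big(\kappa+2R^{-2}(y_*+1)\big)\le e$$
for large $R$. Similarly $\|S(\zeta)^{\pm1}\|\le e^{2|\zeta|/R}$ for real $\zeta\in[-1,1]$. So all partial products of $Q(h)$, and their inverses, have norm at most $e$.

For real $0<h\le h_0$, apply (15) at the points $y=(k+\frac12)h$ and telescope. The interval $[y_*,Kh]$ and the last factor $S(\zeta_K)$ contribute $O(e^{-2R})$. Hence
$$\|Q(h)^{\pm1}-G(h)^{\pm1}\|\le Cy_*e^{-2R}.\tag{16}$$

**The polygon.** Take $N=\lfloor R/2\rfloor$ and
$$g(\theta)=G\big(\tfrac{h_0}4\sin\tfrac\theta2\big).$$
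This function is even and $2\pi$-periodic. Since $\cosh2<4$, it is holomorphic on $|\operatorname{Im}\theta|\le4$, with $\|g^{\pm1}\|\le e$ there.

By Lemma 3, $(W(\theta)-1)/\cos N\theta$ is holomorphic and periodic on this strip. The maximum principle gives
$$\|W(0)-1\|\le\frac{e^{2N}+1}{\sinh4N}\le Ce^{-R}.$$
Put $h_j=\frac{h_0}4\sin(\theta_j/2)$. By (2), (16) and another telescoping sum,
$$\big\|Q(h_1)Q(h_2)^{-1}\cdots Q(h_{2N-1})-e^{\kappa RX}\big\|\le Ce^{-R}+CNe^{2N}y_*e^{-2R}\le e^{-R/2}$$
for large $R$.

Because $S(z)^{-1}=S(-z)$, this product has the required form, and its steps sum to $\kappa R$. Its number of factors is at most
$$\sum_j(y_*/h_j+2)\le Cy_*N\log N\le CR^2\log^2R.\qquad∎$$

### Applying the construction twice

Let the $X_a$ be skew-Hermitian with $\sum_a\|X_a\|\le1/5$. Let $R$ be large, and put $r=\lceil5\log R\rceil$.

**First application: a short, accurate base step.** For complex $|\omega|\le1$, the matrices $\omega X_a/(\kappa r)$ have norms summing to at most $1/r$. The logarithm of their Strang stage is odd, holomorphic and bounded by $1$ on $|z|\le r/3$. By Cauchy's estimates, its nonlinear part is $O(|z|^3r^{-3})$ on $|z|\le1$. So this stage is $r$-admissible.

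Let $z_i$ be the steps given by Proposition 7 with parameter $r$, and put
$$\Phi(\omega)=\prod_iS_2\big(z_i\omega/(\kappa r)\big).$$
Then $\Phi(0)=1$, $\Phi'(0)=X$, and $\|\Phi(\omega)-e^{\omega X}\|\le e^{-r/2}$ on the complex unit disc. Define
$$S_*(z)=\Phi(-z/2)^{-1}\Phi(z/2).$$
This is a product of $O(r^2\log^2r)$ Strang stages. It satisfies
$$S_*(-z)=S_*(z)^{-1},\qquad S_*'(0)=X,\qquad\|S_*(z)-e^{zX}\|\le Ce^{-r/2}\quad(|z|\le1).$$
Both $S_*(z)$ and $e^{zX}$ lie within $1/2$ of the identity, where the logarithm is Lipschitz. Hence $E(z)=z^{-1}\log S_*(z)-X$ is even and holomorphic, with $E(0)=0$. By the maximum principle, $\|E\|\le Ce^{-r/2}\le R^{-2}$. Since $e^{tX}$ is unitary for real $t$, the step $S_*$ is $R$-admissible.

**Second application: a long block.** Apply Proposition 7 to $S_*$ with parameter $R$. We obtain a formula with real coefficients, independent of the $X_a$, that approximates $e^{\kappa RX}$ within $e^{-R/2}$. Its length is at most
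$$Cm\,R^2\log^2R\cdot r^2\log^2r\le CmR^2\log^5R .$$

**Conclusion.** Now suppose only that $\sum_a\|X_a\|\le1$. Take
$$R=\lceil3\log(T/\varepsilon)\rceil,\qquad b=\lceil5T/(\kappa R)\rceil .$$
For $\varepsilon_0$ small, $R$ is large and $b\le2T$. Apply the long block to the matrices $TX_a/(b\kappa R)$, whose norms sum to at most $1/5$, and repeat it $b$ times.

By unitarity the total error is at most $be^{-R/2}\le\varepsilon$. The length is at most
$$Cm\,b\,R^2\log^5R\le Cm(T+L)L\log^5L .$$
Together with Section 5, this proves Theorem 2. ∎
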